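\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\fS}{\mathfrak S}

\title{The Igusa quartic and the Prym map,\\ with a global Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $b$ be the equation of the Igusa quartic. Verra proved that the period map of the quartic threefolds $\{a^2=b\}$, with $a$ a quadratic form, is birationally the degree $36$ cover of $\cA_5$ defined by the double sixes of the Prym map. We prove a biregular version of this theorem, for all the quartics whose associated conic bundle is smooth. On these, Verra's birational map is an open embedding. The image of the period map is the complement of the Andreotti--Mayer divisor $N_0'$ and of exactly one further point. Two such quartics are birational if and only if their intermediate Jacobians are isomorphic. The proofs rest on an isomorphism between $\cA_5\setminus N_0'$ and the quotient by $W(E_6)$ of an explicit affine open set of a Lagrangian Grassmannian. We also describe the Siegel modular forms of degree five as invariants of $W(E_6)$, and show that the moving slope of $\cA_5$ is $116/15$.
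\end{abstract}
\maketitle

\section{Introduction and preliminaries}

The Igusa quartic threefold and its dual, the Segre cubic, belong to nineteenth century geometry. Verra \cite{V} has shown that they also govern the Prym map
$$\mathfrak p:\mathcal R_6\to\cA_5$$
over a general point of $\cA_5$. In this paper we remove the generality assumption from his main theorem. Our results are Theorems {\sf A, B, C, D} below. Before stating them we fix the notation and list the published facts that we use. We work over $\CC$.

Let $V=\CC^6/\CC(1,\dots,1)$ and $\PP^4=\PP(V)$. If vectors are represented by coordinates with sum zero, the Igusa quartic $B$ has equation
$$b=4\sum w_i^4-\Big(\sum w_i^2\Big)^2.$$
Its group of projective automorphisms is $\fS_6$, and its dual is the Segre cubic $B^*=\{\sum p_i=\sum p_i^3=0\}$. The singular locus of $B$ consists of the line $\{w_1=w_2,\ w_3=w_4,\ w_5=w_6\}$ and its translates, $15$ in all. Two of them meet exactly when they share a pair $ij$, and they meet at the triple point $e_i+e_j$. The hyperplanes cutting a double quadric on $B$ are the $n^\perp$, where $n$ is one of the ten nodes of $B^*$. We write $(123|456)$ for the node $(1,1,1,-1,-1,-1)$, and so on. On $n^\perp$ one has $b=q_n^2$, with $q_n=\sum n_iw_i^2$. See \cite{Dol, CKS}.

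Let $S$ be a smooth two-dimensional linear section of the Grassmannian of planes of $\PP^4$. It is a quintic Del Pezzo surface, unique up to projective equivalence. Let $\PP\to S$ be its universal plane and $t:\PP\to\PP^4$ the tautological map. After a change of coordinates the following holds, see \cite{CKS}, \cite[\S2]{FV} and \cite[\S\S2--4]{V}.

\smallskip
(I) The map $t$ has degree two and branch divisor $B$. It is finite over $\PP^4\setminus\Sing B$ and its other fibres are curves. The lines dual to the planes of $S$ lie on $B^*$. One has $\omega_\PP=\OO_\PP(-3)$, $H^0(\OO_\PP(1))=V^*$ and
$$H^0(\OO_\PP(2))=\Sym^2V^*\oplus\CC r,\qquad r^2=b.$$

A quadratic form $a$ on $V$ defines an \emph{$E_6$-quartic} $X_a$ and a conic bundle $Q_a\to S$:
$$X_a=\{a^2=b\}\subset\PP^4,\qquad Q_a=\{a=r\}\subset\PP.$$
The map $t:Q_a\to X_a$ is an isomorphism outside $\Sing B$.

(II) For general $a$, the threefold $Q_a$ is smooth and its discriminant is a smooth Prym curve $(C,\eta)$, with $C\in|-2K_S|$. The vertices of the singular fibres map $C$ to $\PP^4$ by $\omega_C\otimes\eta$. The intermediate Jacobians $JQ_a$ and $JQ_{-a}$ are both isomorphic to the Prym variety of $(C,\eta)$.

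\smallskip
We also need some facts on moduli. Let $N_0'\subset\cA_5$ be the closure of the locus where the theta divisor has a singular point that is not $2$-torsion. Let $\cA_5'=\cA_5\cup D$ be Mumford's partial compactification and $\lambda$ the Hodge class.

(III) The map $\mathfrak p$ has degree $27$, \cite{DS}. Its codifferential at $(C,\eta)$ is the multiplication $\Sym^2H^0(\omega_C\otimes\eta)\to H^0(\omega_C^2)$, \cite[7.5]{B1}.

(IV) The rational class group of $\cA_5'$ has basis $\lambda,D$, and the canonical class is $6\lambda-D$. The locus $N_0'$ is an irreducible divisor of class $108\lambda-14D$, \cite{Mu, De}.

(V) The ramification divisor of $\mathfrak p$ is irreducible and dominates $N_0'$. The boundary divisor $\Delta_0'\subset\overline{\mathcal R}_6$ dominates $D$. Its general point is an irreducible one-nodal curve with a $2$-torsion line bundle that is nontrivial on the normalization. See \cite{FGSV}.

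(VI) One has $\Aut S=\fS_5$, the representation $H^0(-K_S)$ is irreducible, and $|-2K_S|/\fS_5\dashrightarrow\mathcal M_6$ is birational, \cite{SB}. Moreover $H^1(\Omega_S(-K_S))=0$, \cite{T}. By Serre duality this gives $H^0(T_S|_C)=0$ for $C\in|-2K_S|$. So the moduli map is quasi-finite on the stable members of $|-2K_S|$.

\smallskip
Let $\mathcal X$ be the moduli space of $E_6$-quartics modulo $\Aut B$ and $\mathfrak j:\mathcal X\dashrightarrow\cA_5$ its period map. By Donagi \cite{Do}, a general fibre of $\mathfrak p$ has the structure of the $27$ lines of a cubic surface. Its double sixes define a cover $\mathfrak j':\mathcal D_6\to\cA_5$ of degree $36$. The main theorem of \cite{V} says that $\mathfrak j=\mathfrak j'\circ\phi$, where $\phi:\mathcal X\dashrightarrow\mathcal D_6$ is birational. It does not say where $\phi$ is an isomorphism, nor which abelian varieties are periods.

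\begin{definition}
The quartic $X_a$ is \emph{regular} if $Q_a$ is smooth. We denote by $\mathcal X^\circ\subset\mathcal X$ the open set of regular quartics.
\end{definition}

We will see that regularity, and the period $JX_a:=JQ_a$, depend only on the point of $\mathcal X$. Every $X_a$ whose singularities are $30$ nodes on $\Sing B$ is regular, see Remark \ref{nodal}. We set $\cA_5^\circ=\cA_5\setminus N_0'$, and we denote by $\mathcal D_6^\circ$ the normalization of $\cA_5^\circ$ in the function field of $\mathcal D_6$.

In section 2 we construct a $10$-dimensional symplectic space $U$, an action of $W=W(E_6)$ on it, and an invariant fourfold $Z\subset\PP(U)$. Let $\LL$ be the Lagrangian Grassmannian of $U$ and put
$$\Delta=\{A\in\LL\mid\PP(A)\cap Z\neq\emptyset\},\qquad\LL^\circ=\LL\setminus\Delta.$$
Each quadratic form $a$ has a graph $A_a\in\LL$, and $X_a$ is regular if and only if $A_a\in\LL^\circ$.

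\medskip\noindent
{\sf Theorem A} {\it The assignment $A_a\mapsto JX_a$ extends to an isomorphism of affine varieties
$$\LL^\circ/W\ \cong\ \cA_5\setminus N_0'.$$
It is also an isomorphism of orbifolds. In particular, if $A$ corresponds to $(J,\Theta)$, the stabilizer of $A$ in $W$ is isomorphic to $\Aut(J,\Theta)/\pm1$.}

\medskip
Our main application is the biregular form of Verra's theorem.

\medskip\noindent
{\sf Theorem B} {\it (1) The map $\phi$ restricts to an open embedding $\mathcal X^\circ\subset\mathcal D_6^\circ$, whose complement is an irreducible divisor. Local Torelli holds at every regular quartic. Two regular quartics $X_a,X_{a'}$ have the same period if and only if $A_{a'}\in WA_a$.

(2) There is exactly one point $J_0\in\cA_5\setminus N_0'$ which is not the period of a regular quartic, and
$$\mathfrak j(\mathcal X^\circ)=\cA_5\setminus(N_0'\cup\{J_0\}).$$
The principally polarized abelian variety $J_0$ has $1296$ automorphisms.}

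\medskip\noindent
{\sf Theorem C} {\it Two regular $E_6$-quartics are birational if and only if they have the same period. None of them is rational.}

\medskip
The divisor $N_0'$ is recovered by blowing up a $W$-orbit of $36$ points of $\LL$. Let $\mathcal I$ be the ideal sheaf of this orbit, and $M_k$ the space of Siegel modular forms of degree five, level one and weight $k$. Recall that $M_k=0$ for odd $k$. The \emph{moving slope} of $\cA_5$ is the infimum of $k/m$ over the classes $k\lambda-mD$, $m>0$, some multiple of which moves without fixed components.

\medskip\noindent
{\sf Theorem D} {\it There is an isomorphism of graded rings
$$\bigoplus_{k\ge0}M_{2k}\ \cong\ \bigoplus_{k\geq0}H^0\big(\LL,\mathcal I^{15k}(7k)\big)^W.$$
The moving slope of $\cA_5$ is $116/15$, and it is attained.}

\medskip
Let us indicate what comes from earlier work. The conic bundles $Q_a$ are due to Farkas and Verra \cite{FV}. Carasca and Redigolo \cite{CR} have recently extended their model to special curves, in order to compute the Chow ring of $\mathcal R_6$. Lagrangian degeneracy loci go back to \cite{EPW}. Their use to relate quadric fibrations is modelled on the theory of Gushel--Mukai varieties \cite{DK}, where Lagrangian data also produce birational equivalences. Irrationality in the $\fS_6$-invariant pencil of quartics was proved in \cite{B2, CKS}, and the last assertion of Theorem {\sf C} uses the same criterion. Theorem {\sf D} is an analogue of the descriptions of modular forms of degree two and three by invariants, \cite{I, CFG}. The slope of the effective cone of $\cA_5$ is $54/7$ by \cite{FGSV}. For the moving slope, the best bound known to us was the upper bound $271/35$ of \cite{GIMS}.

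We do not study quartics which are not regular, nor the special points of $N_0'$.

\section{Symplectic geometry in $\PP^9$: the congruence $S$ and the Weyl group}

We view $S$ as $\overline{\mathcal M}_{0,5}$. A point $y\in S$ is represented by five nonzero vectors $x_1,\dots,x_5\in\CC^2$, no three of which are proportional. We put $[ij]=\det(x_i,x_j)$. Forgetting $x_i$ defines a conic bundle $f_i:S\to\PP^1$, whose fibre has class $h_i$. As is well known, $\sum h_i=-2K_S$, the morphisms $(f_i,f_j)$ are birational, and $(f_1,\dots,f_5)$ is an embedding. The two-dimensional space $U_i=H^0(\OO_S(h_i))$ is spanned by the products $[jk][lm]$ not involving $i$. We set
$$U=U_1\oplus\dots\oplus U_5,\qquad\Lambda_y=\{(u_i)\in U\mid u_i(y)=0\text{ for all }i\}.$$
The spaces $\Lambda_y$ form a subbundle $\Lambda\cong\bigoplus\OO_S(-h_i)$ of $U\otimes\OO_S$.

The group $\fS_5$ permutes the indices. The representation $U_5$ of $\fS_4$ has type $(2,2)$, so its determinant is the sign. Hence $U$ has a symplectic form $\omega=\sum\omega_i$, with $\omega_i\in\wedge^2U_i^*$, on which $\fS_5$ acts by the sign. Every $\Lambda_y$ is Lagrangian. By the branching rule
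$$U=V\oplus A_0,$$
where $V$ is irreducible of type $(3,2)$ and $A_0$ is irreducible of type $(2,2,1)$. The notation $V$ is justified by Proposition \ref{congruence}. Each summand is self-dual and is not isomorphic to its twist by the sign. So both are Lagrangian, and $\omega$ identifies $A_0$ with $V^*$.

Let $s$ be the involution which is $1$ on $V$ and $-1$ on $A_0$. Let $\Gamma\cong W(D_5)$ be the group generated by $\fS_5$ and the sign changes of an even number of the $U_i$.

\begin{proposition}\label{weyl}
The group $W$ generated by $\Gamma$ and $s$ is the Weyl group of $E_6$, and $s$ is one of its reflections. It preserves $\omega$ up to sign and acts faithfully on $\LL$.
\end{proposition}

\begin{proof}
Let $\tau=(45)$ and let $\epsilon$ be the sign change of $U_4$ and $U_5$. Then $(12),(23),(34),\tau,\epsilon\tau$ are Coxeter generators of $\Gamma$. Since $s$ commutes with $\fS_5$, we obtain a representation of $W(E_6)$ once we know that $(s\epsilon\tau)^3=1$, that is, $(s\epsilon)^3=\tau$.

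The sum of all transpositions acts on an irreducible representation by the sum of the contents of its diagram. This is $2$, $-2$ and $0$ for the types $(3,2)$, $(2,2,1)$ and $(2,2)$. Hence $s$ is half the sum of the ten transpositions, and
\begin{equation}\label{sformula}
su=\frac12\sum_{j\ne i}(ij)u\qquad\text{for }u\in U_i.
\end{equation}
Both $s$ and $\epsilon$ commute with $\fS_3\times\langle\tau\rangle$. Let $\varrho_\pm$ be the two-dimensional irreducible representation of this group on which $\tau=\pm1$. Then
$$V=1\oplus\varrho_+\oplus\varrho_-,\qquad A_0=\mathrm{sgn}\oplus\varrho_+\oplus\varrho_-,\qquad U_4\oplus U_5=\varrho_+\oplus\varrho_-.$$
On the two one-dimensional summands we have $\epsilon=1$ and $s=\tau$. On the multiplicity space of $\varrho_\pm$, both $s$ and $\epsilon$ have eigenvalues $1,-1$. By (\ref{sformula}), the diagonal entry of $s$ at the $(-1)$-eigenvector of $\epsilon$ is $\pm\frac12$. So $s\epsilon$ has determinant $1$ and trace $\mp1$, and its cube is $\pm1$. This proves the relation.

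The generators preserve $\omega$ up to sign. The group $\Gamma$ acts faithfully on $\LL$, and every nontrivial normal subgroup of $W(E_6)$ has index at most two. So the action is faithful.
\end{proof}

Thus $U$ is the $10$-dimensional irreducible representation of $W(E_6)$, familiar from Coble's covariants of cubic surfaces \cite{CGL}. We will not need this interpretation.

Let $a$ be a quadratic form on a subspace $T\subset V$. It defines the Lagrangian space
$$A(T,a)=\{w+w'\mid w\in T,\ w'\in A_0,\ \omega(w',\cdot)=a(w,\cdot)\text{ on }T\}.$$
Every Lagrangian space is of this form in a unique way. We have $A(T,a)\cap A_0=T^\perp$ and $sA(T,a)=A(T,-a)$. If $T+T'=V$, projection to $V$ gives
\begin{equation}\label{meet}
A(T,a)\cap A(T',a')\ \cong\ \ker\,(a-a')|_{T\cap T'}.
\end{equation}
We put $A_a=A(V,a)=\{w+\hat a(w)\}$, where $\hat a:V\to A_0$ is the polarization of $a$. Let $P_y\subset V$ be the projection of $\Lambda_y$, and let $K_y=P_y^\perp=\Lambda_y\cap A_0$. When these have constant dimension they form bundles $\cP$ and $\mathcal K$.

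\begin{proposition}\label{congruence}
The spaces $P_y$ have dimension three, and $y\mapsto P_y$ embeds $S$ as a linear section of the Grassmannian. So $\PP=\PP(\cP)$. After rescaling $\omega$, we have $\Lambda_y=A(P_y,r)$ for all $y$.
\end{proposition}

\begin{proof}
The substitution $x_i=(1,\xi_i)$ maps $U$ onto the Specht module of type $(3,2)$. We identify it with the projection $U\to V$. Its kernel $A_0$ contains the vectors $[lm]([jk]+[ki]+[ij])$, and by irreducibility it is spanned by them.

Evaluating the five components of such a vector at $y$, we get $[lm]$ times the Cramer relation among $x_i,x_j,x_k$. So the evaluation $A_0\to\CC^5$ takes values in the three-dimensional space of linear relations among $x_1,\dots,x_5$. Renumber so that the proportional pairs are among $\{1,4\}$ and $\{2,5\}$. Then the triples $\{1,2,k\}$, $k=3,4,5$, give three independent relations. Hence $\dim K_y=2$ and $\dim P_y=3$.

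We have $\det\cP\cong\det\mathcal K$, and their product is $\det\Lambda=\OO_S(2K_S)$. So both are $\OO_S(K_S)$. Since $H^0(-K_S)$ is irreducible, $y\mapsto P_y$ is the anticanonical embedding, and its image spans a $\PP^5$. The five Pl\"ucker quadrics form an irreducible representation of $\fS_5$, and they do not all vanish on this $\PP^5$. So they restrict to the five quadrics which cut out $S$.

Write $\Lambda_y=A(P_y,r_y)$. The forms $r_y$ define a section of $\OO_\PP(2)$ on which $\fS_5$ acts by the sign. The sign does not occur in $\Sym^2V^*$, so this section is a multiple of $r$. If it were zero, $\mathcal K$ would be a direct summand of $\Lambda$. By the Krull--Schmidt theorem we would get $-K_S=h_i+h_j$, which is false.
\end{proof}

To define $Z$, let $v\in\Lambda_y$ and let $\dot y$ be a tangent vector at $y$. Move $v$ inside the bundle $\Lambda$ in the direction $\dot y$, with velocity $\dot v\in U$, and set
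$$\gamma_y(v)(\dot y)=\omega(v,\dot v).$$
This is a well defined quadratic map $\gamma_y:\Lambda_y\to T_y^*S$. In suitable local frames of the five summands of $\Lambda$ it reads $\gamma=\sum c_i^2\,df_i$. Write $v=w+w'$ with $w\in V$, $w'\in A_0$. Differentiating $r=\omega(w',w)$, we find
\begin{equation}\label{dr}
dr=2\,\omega(w',dw)-\gamma_y(v)
\end{equation}
at the point $(y,w)$ of the total space of $\cP$. This holds for every lift $v\in\Lambda_y$ of $w$.

\begin{definition}
$Z\subset\PP(U)$ is the image of $\tilde Z=\{\gamma=0\}\subset\PP(\Lambda)$.
\end{definition}

\begin{proposition}\label{Z}
$Z$ is an irreducible $W$-invariant fourfold, and $Z\cap\PP(A_0)=B^*$. The set $\Delta$ is an irreducible $W$-invariant divisor of $\LL$.
\end{proposition}

\begin{proof}
Every component of $\tilde Z$ has dimension at least four. The $df_i$ span $T_y^*S$, so the fibre of $\tilde Z$ over $y$ is cut out in $\PP^4$ by two independent diagonal quadrics. These have no common factor, since a reducible diagonal quadric is determined by either of its factors. So all fibres are surfaces. For general $y$ the $df_i$ are pairwise independent, and the fibre is a smooth quartic Del Pezzo surface. Hence $\tilde Z$ is an irreducible fourfold.

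Where $b(w)\neq0$ the map $t$ is \'etale, and $r$ is a branch of $\sqrt b$ on $V$. By (\ref{dr}), $w+\frac12dr$ lies in $\Lambda_y$, and it is the only lift of $w$ with $\gamma_y=0$. Therefore the cone over $Z$ is the closure of the set of vectors
$$w\pm\tfrac12\,d\sqrt b\,(w),\qquad b(w)\ne0.$$
So $Z$ has dimension four and is invariant under $s$. It is invariant under $\Gamma$ by construction.

A vector of $K_y$ can be moved inside $\mathcal K\subset A_0\otimes\OO_S$, so $\gamma_y$ vanishes on $K_y$. Hence $Z\cap\PP(A_0)$ is the union of the lines $\PP(K_y)$, which lie on $B^*$ by (I). These lines form a two-dimensional family and span $\PP(A_0)$, so their union is all of $B^*$.

Finally, $\Delta$ is the image of a bundle over $Z$ with fibre the Lagrangian Grassmannian of $\CC^8$. So it is irreducible of dimension at most $14$. It is the intersection of $\LL$ with the Chow hypersurface of $Z$, hence a divisor.
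\end{proof}

\begin{proposition}\label{smooth}
(1) $Q_a$ is smooth if and only if $A_a\notin\Delta$.

(2) Let $p\in\PP(A_0)\setminus B^*$. If the scheme $\{p=a-r=0\}\subset\PP$ is a smooth surface, then $A(p^\perp,a)\notin\Delta$.
\end{proposition}

\begin{proof}
By (\ref{dr}), for every lift $v=w+w'\in\Lambda_y$ of $w$ we have
$$d(a-r)=2\,\omega(\hat a(w)-w',dw)+\gamma_y(v).$$
If $0\ne v\in A_a\cap\Lambda_y$ and $\gamma_y(v)=0$, then $Q_a$ is singular at $(y,w)$. Conversely, suppose $d(a-r)=0$ at $(y,w)$. Restricting to $P_y$ gives $\hat a(w)-w'\in K_y$. So we may take $w'=\hat a(w)$, and then $\gamma_y(v)=0$. This proves (1).

For (2), suppose $0\neq v\in A(p^\perp,a)\cap\Lambda_y$ and $\gamma_y(v)=0$. Then $w\neq0$, because $p\notin Z$. We have $p(w)=0$, $a(w)=r(y,w)$ and $\hat a(w)-w'\in\CC p$. So $d(a-r)$ is a multiple of $dp$ at a point of the surface, which is a contradiction.
\end{proof}

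The centralizer of $s$ in $W$ is $W_s=\langle s\rangle\times\fS_6$, where $\fS_6\supset\fS_5$. It preserves $V$, $A_0$ and $Z$. Since $b(w)=\omega(w',w)^2$ on the cone over $Z$, it also preserves $b$. The group $\fS_6$ acts faithfully on $\PP^4$ because $\fS_5$ does, so it is $\Aut B$. An element $g\in\fS_6$ sends $A(T,a)$ to $A(gT,\pm a\circ g^{-1})$. Consequently regularity is a property of the point of $\mathcal X$, and
\begin{equation}\label{chart}
\mathcal X^\circ=\{A\in\LL^\circ\mid A\cap A_0=0\}/W_s.
\end{equation}

\begin{remark}\label{nodal}
Suppose that the singularities of $X_a$ are nodes lying on $\Sing B$, and that $X_a\cap\Sing B$ consists of these nodes. Then $Q_a$ is a hypersurface which is regular in codimension one, hence normal. It has a curve over each node, so locally it is one of the two small resolutions. Thus $X_a$ is regular.
\end{remark}

\section{Prym curves associated to a Lagrangian space}

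Besides $\Delta$, we have to consider a second special locus,
$$\Xi=\{A\in\LL\mid\dim A\cap\Lambda_y\ge2\text{ for some }y\in S\}.$$
For fixed $y$, this condition defines an irreducible Schubert variety of codimension three. So $\Xi$ is closed and irreducible, of dimension at most $14$. Unlike $\Delta$, it is moved by the Weyl group.

\begin{lemma}\label{xi}
One has $s\Xi\ne\Xi$.
\end{lemma}

\begin{proof}
Fix $y$ outside the lines of $S$, with $r|_{P_y}\neq0$. Choose a linear form $l$ on $P_y$ such that $2r+l^2$ has rank at least two. Consider the affine space of quadratic forms $a$ with $a|_{P_y}=r+l^2$. By (\ref{meet}), all of them satisfy $A_a\in\Xi$. It suffices to find one such that $(a+r)|_{P_z}$ has rank at least two for every $z\in S$, since then $A_{-a}\notin\Xi$.

For $z=y$ this holds by the choice of $l$. For $z\neq y$, the space $P_y\cap P_z$ is one-dimensional. Otherwise the pencil spanned by the two planes would be a line of $S$ through $y$. So $(a+r)|_{P_z}$ runs over the five-dimensional affine space of forms with a prescribed restriction to $P_y\cap P_z$. The forms of rank at most one have codimension three in it. As $\dim S=2$, a general $a$ will do.
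\end{proof}

Let $\mathcal E=\bigoplus\OO_S(h_i)=(U\otimes\OO_S)/\Lambda$. Each $A\in\LL$ gives a map $A\otimes\OO_S\to\mathcal E$, with kernel $A\cap\Lambda_y$ at $y$. We call $A$ \emph{admissible} if $A\notin\Xi$ and the determinant of this map is not identically zero. In that case the determinant defines a curve $C_A\in|-2K_S|$. We get an exact sequence
\begin{equation}\label{res}
0\to A\otimes\OO_S\to\mathcal E\to\cF_A\to0,
\end{equation}
where $\cF_A$ is a globally generated line bundle on $C_A$. We put $\eta_A=\cF_A\otimes\omega_{C_A}^{-1}$.

\begin{proposition}\label{prym}
Let $A$ be admissible.
\begin{enumerate}
\item $\eta_A$ is a nontrivial $2$-torsion line bundle.
\item If $A'$ is admissible, $C_{A'}=C_A$ and $\eta_{A'}\cong\eta_A$, then $A'$ is obtained from $A$ by sign changes of the $U_i$.
\item The multiplication $\Sym^2H^0(\cF_A)\to H^0(\cF_A^2)$ is bijective.
\item $C_A$ is smooth if and only if $A\notin\Delta$.
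\end{enumerate}
Moreover every $A\notin\Delta\cup\Xi$ is admissible.
\end{proposition}

\begin{proof}
We write $C=C_A$ and $\cF=\cF_A$.

(1) Let $\mathcal N$ be the kernel of $A\otimes\OO_C\to\mathcal E|_C$. Since $A$ and $\Lambda$ are Lagrangian, $\omega$ identifies $\mathcal N$ with $\cF^{-1}$. Taking determinants gives $\cF\otimes\mathcal N^{-1}\cong\det\mathcal E|_C=\omega_C^2$. Hence $\eta_A^2\cong\OO_C$. By (\ref{res}) we have $H^0(\cF)=U/A$, which has dimension $5$, whereas $h^0(\omega_C)=6$.

(2) The bundles $\OO_S(-h_i)$ and $\OO_S(h_j-h_i)$, $j\ne i$, have no cohomology, as one sees on $\PP^1\times\PP^1$. So (\ref{res}) shows that $\operatorname{Hom}(\OO_S(h_i),\cF)$ is one-dimensional, generated by the given map. It follows that $A'=\delta A$, where $\delta$ acts on each $U_i$ by a nonzero scalar. As $A$ and $A'$ are both Lagrangian, $\delta^2A\subset A^\perp=A$.

Suppose that $\delta^2$ is not a scalar. Then $A$ splits according to a nontrivial partition $I\sqcup J$ of the five indices. So $C$ is the sum of two curves, of classes $\sum_Ih_i$ and $\sum_Jh_j$. These curves meet, and at a common point $\dim A\cap\Lambda_y\ge2$. This is excluded, so $\delta$ is proportional to a sign change.

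(3) Locally, $A\otimes\OO_S\to\mathcal E$ is the direct sum of an isomorphism and of multiplication by an equation of $C$. So its symmetric square is an exact sequence
\begin{equation}\label{sym}
0\to\wedge^2A\otimes\OO_S\to A\otimes\mathcal E\to\Sym^2\mathcal E\to\cF^2\to0.
\end{equation}
The first three terms have no higher cohomology, and $H^0(\Sym^2\mathcal E)=\Sym^2U$. Thus $H^0(\cF^2)=\Sym^2U/(A\cdot U)=\Sym^2(U/A)$.

(4) At a point where $A\cap\Lambda_y=\CC v$, the differential of the determinant is a nonzero multiple of $\gamma_y(v)$. This proves (4) and the last assertion.
\end{proof}

Let $\LL^{sm}=\LL\setminus(\Delta\cup\Xi)$. We denote by $\wp:\LL^{sm}\to\cA_5$ the morphism which sends $A$ to the Prym variety of $(C_A,\eta_A)$.

\begin{proposition}\label{wp}
The morphism $\wp$ is quasi-finite, it is $W$-invariant as a rational map, and $\wp(A_a)=JQ_a$ for general $a$. The extension $\CC(\LL)/\CC(\cA_5)$ is Galois with group $W$, and $\CC(\mathcal R_6)$ is the fixed field of $\Gamma$.
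\end{proposition}

\begin{proof}
By Proposition \ref{prym}(2), the map $A\mapsto C_A$ is quasi-finite. So it dominates the $15$-dimensional system $|-2K_S|$. By (VI), the map $\LL^{sm}\to\mathcal R_6$ is quasi-finite and its general fibre is a $\Gamma$-orbit. Since $\mathcal R_6$ is irreducible of dimension $15$, its function field is $\CC(\LL)^\Gamma$. By Proposition \ref{prym}(3) and (III), the Prym map is unramified at every $(C_A,\eta_A)$. Hence $\wp$ is quasi-finite.

For $A=A_a$, formula (\ref{meet}) identifies $C_A$ with the discriminant curve of $Q_a$, and $\mathcal N=\cF_A^{-1}$ with the bundle of vertices of its singular fibres. By (II), the discriminant of $Q_a$ is $(C_A,\eta_A)$, and
$$\wp(A_a)=JQ_a=JQ_{-a}=\wp(sA_a).$$
Thus $\CC(\cA_5)\subset\CC(\LL)^W\subset\CC(\LL)^\Gamma$. The last field has degree $27$ over each of the other two, so these coincide.
\end{proof}

\section{The complement of the Andreotti--Mayer divisor}

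To pass from function fields to varieties we use that both $\LL^\circ/W$ and $\cA_5^\circ$ are affine. This reduces the comparison to codimension one.

\begin{lemma}\label{small}
No nontrivial element of $W$ fixes a divisor of $\LL$ pointwise. The same holds for $\mathrm{Sp}_{10}(\mathbb Z)/\pm1$ acting on the Siegel space.
\end{lemma}

\begin{proof}
In both cases, the eigenvalues on the tangent space at a fixed point have the form $\mu_i\mu_j$, $1\le i\le j\le5$. Suppose that all of them but one are equal to $1$, and let $k$ be an index not involved in the exception. Then $\mu_k\mu_i=1$ for all $i$. So all the $\mu_i$ are equal, and all the products are $1$.
\end{proof}

\begin{theorem}[Theorem A]
The map $\wp$ extends to $\LL^\circ$ and induces an isomorphism $\LL^\circ/W\cong\cA_5^\circ$, of varieties and of orbifolds.
\end{theorem}

\begin{proof}
Let $\LL'\subset\LL^\circ$ be the union of the $W$-translates of $\LL^{sm}$. Its complement in $\LL^\circ$ lies in $\Xi\cap s\Xi$, which has codimension at least two by Lemma \ref{xi}. By Proposition \ref{wp}, $\wp$ induces a birational quasi-finite morphism $\LL'/W\to\cA_5$. By Zariski's main theorem, it is an isomorphism onto an open set $\mathcal U$.

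By Lemma \ref{small}, the extension $\CC(\LL)/\CC(\cA_5)$ is unramified over every prime divisor which meets $\mathcal U$. By (V), its subextension $\CC(\mathcal R_6)$ is ramified over $N_0'$. Therefore $\mathcal U\subset\cA_5^\circ$.

Suppose that a second prime divisor $N$ of $\cA_5$ misses $\mathcal U$. The class group of $\cA_5$ has rank one, so some rational function has a nonzero divisor supported on $N\cup N_0'$. This function is a unit on $\LL'$. Its divisor on $\LL$ is then a multiple of the irreducible divisor $\Delta$, so it is constant. This is a contradiction. Hence the complement of $\mathcal U$ in $\cA_5^\circ$ has codimension at least two.

By normality we obtain
$$\OO(\cA_5^\circ)=\OO(\mathcal U)=\OO(\LL')^W=\OO(\LL^\circ)^W.$$
The variety $\LL^\circ$ is affine, since $\Delta$ is ample. By (IV), $N_0'$ is the zero set of a cusp form. So $\cA_5^\circ$ is the complement of an ample divisor in the Satake compactification, and it is affine too. This proves the isomorphism of varieties.

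Locally, each side is the quotient of a ball by a finite group without pseudo-reflections. By Prill's theorem \cite{P}, an isomorphism of such quotients lifts to the balls and identifies the two groups.
\end{proof}

By density, $\wp(A_a)=JQ_a$ for every regular $X_a$. In particular $JQ_a$ depends only on the point of $\mathcal X^\circ$.

\section{The period map $\mathfrak j$ and the thirty-six Lagrangian spaces}

The $W$-orbit of $A_0$ consists of the $(-1)$-eigenspaces of the $36$ reflections. We call them the \emph{special} Lagrangian spaces. By (\ref{chart}), the point $\wp(A)$ is the period of a regular quartic if and only if $A$ is transversal to some special space. We first describe the special spaces in terms of $B$.

\begin{lemma}\label{special}
The special spaces are $A_0$, the $15$ spaces $A(L,0)$, where $\PP(L)$ is a singular line of $B$, and the $20$ spaces $A(n^\perp,\pm q_n)$. Moreover, the fibre of $t$ over a triple point of $B$ contains at least two irreducible curves.
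\end{lemma}

\begin{proof}
The orbits of $W_s$ on the reflections have lengths $1,15,20$. They are represented by $s$, $\tau$, $\epsilon\tau$. Let $\ell\subset S$ be the line $[45]=0$. Let $F$ be the span of $[23][45]$, $[31][45]$, $[12][45]$, and let $L$ be its two-dimensional projection to $V$. For $y\in\ell$ we have
$$\Lambda_y=F\oplus\langle c,\tau c\rangle,$$
where $c\in U_5$ vanishes at $y$. The point $[c]$ runs over $\PP(U_5)$ as $y$ runs over $\ell$. The fibres of $t$ over $\PP(L)$ contain a copy of $\ell$, so $\PP(L)\subset\Sing B$.

The $(-1)$-eigenspace of $\tau$ is $F\oplus\{c-\tau c\mid c\in U_5\}$. It is $s$-invariant and projects onto $L$, so it is $A(L,0)$.

The $(-1)$-eigenspace of $\epsilon\tau$ is $F\oplus\{c+\tau c\mid c\in U_5\}$. Write it as $A(T,q)$. For $y\in\ell$, its intersection with $\Lambda_y$ projects onto $P_y$. So $T$ is the hyperplane swept out by these $P_y$, and $q=r$ on each of them. Hence $b|_T=q^2$, that is, $T=n^\perp$ and $q=\pm q_n$. Applying $W_s$ gives the list.

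Finally, $[12][45]$ lies in $\Lambda_y$ for all $y$ on the two lines $[12]=0$ and $[45]=0$. Its projection lies on two singular lines of $B$, so it is a triple point. The $15$ products $[ij][kl]$ give all the triple points.
\end{proof}

\begin{proposition}\label{base}
Exactly $80$ points of $\LL^\circ$ meet all the special spaces nontrivially. They form a single $W$-orbit.
\end{proposition}

\begin{proof}
Let $A$ be such a point. The space $\PP(A\cap A_0)$ misses the hypersurface $B^*\subset Z$. So it is a single point $p\notin B^*$, and $A=A(p^\perp,a)$. Consider the graph on $\{1,\dots,6\}$ whose edges are the pairs with $p_i+p_j=0$. Two disjoint edges would give $p\in B^*$. So the graph is a triangle or a star, and a star has at most four edges because $\sum p_i=0$. In particular $\PP(p^\perp)$ contains no singular line of $B$. By (\ref{meet}) and Lemma \ref{special}, the hypothesis on $A$ means the following.
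\begin{itemize}
\item[(a)] The form $a$ vanishes on $\PP(p^\perp)\cap\Sing B$.
\item[(b)] For every node $n$, both $a+q_n$ and $a-q_n$ are degenerate on $\Pi_n=p^\perp\cap n^\perp$.
\end{itemize}

The quadric $\{q_n=0\}\subset\PP(n^\perp)$ contains six singular lines of $B$. They meet $\PP(\Pi_n)$ in $6-k$ distinct points, where $k$ is the number of edges joining the two halves of $n$. Suppose that $k\le1$ and that $q_n|_{\Pi_n}$ is nondegenerate. By (a), $a|_{\Pi_n}$ is a multiple of $q_n|_{\Pi_n}$, and this contradicts (b). So for $k\le1$ the plane is tangent to the quadric, that is,
\begin{equation}\label{tangent}
\sum n_ip_i^2=0.
\end{equation}
We now go through the possible graphs.

\smallskip
\emph{At most two edges.} We may assume that they are among $12$ and $13$. Then (\ref{tangent}) holds for $(123|456)$, and for all $(12i|3jk)$ and $(13i|2jk)$ with $\{i,j,k\}=\{4,5,6\}$. These equations force all the $p_i^2$ to be equal. So $p$ is a node of $B^*$, a contradiction.

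\smallskip
\emph{A star with three edges.} Here $p=(1,-1,-1,-1,p_5,p_6)$ with $p_5+p_6=2$. Equation (\ref{tangent}) for $(123|456)$ gives $p_5^2+p_6^2=2$. So $p_5=p_6=1$, and again $p$ is a node.

\smallskip
\emph{A star with four edges.} Here $p=(-1,-1,-1,-1,1,3)$. We parametrize $p^\perp$ by $w=(y_1,y_2,y_3,y_4,\sum y_i,0)$. By (a), the form $a$ vanishes at the coordinate points and at the permutations of $(1,1,-1,-1)$. Thus $a=\sum_{i<j}a_{ij}y_iy_j$, with $a_{ij}=-a_{kl}$ for complementary pairs.

For $n=(123|456)$, the space $\Pi_n$ is $\{y_4=0\}$ and $q_n=-2(y_1y_2+y_1y_3+y_2y_3)$. By (b), both $2$ and $-2$ occur among $a_{12},a_{13},a_{23}$. The same holds for each of the four triples in $\{1,2,3,4\}$. So the pairs with $a_{ij}=2$ intersect one another, and every triple contains one of them. They must then be the three pairs of one triple. On that triple the value $-2$ does not occur, a contradiction.

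\smallskip
\emph{A triangle.} Here $p_1=p_2=p_3=0$. By (\ref{tangent}) for $(123|456)$, we have $p=(0,0,0,1,\zeta,\zeta^2)$ with $\zeta$ a primitive cube root of unity. We parametrize $p^\perp$ by
$$w=(y_2+y_3,\ y_1+y_3,\ y_1+y_2,\ z,\ \zeta z,\ \zeta^2z),$$
and denote by $\sigma_1,\sigma_2,\sigma_3$ the elementary symmetric functions of $y_1,y_2,y_3$. The set $\PP(p^\perp)\cap\Sing B$ consists of nine points. Three are the coordinate points of the plane $z=0$, which are triple points of $B$. The other six are given by $\sigma_1=\sigma_2=\sigma_3+z^3=0$, and they lie three by three on the two lines $\sigma_1=\sigma_2=0$. So (a) says that
$$a=c\,\sigma_2+m\,\sigma_1z,\qquad c,m\in\CC.$$

For $n=(123|456)$ the forms $a\pm q_n$ are multiples of $\sigma_2$ on $\Pi_n=\{\sigma_1=0\}$, so (b) holds. For $n=(124|356)$ we have $\Pi_n=\{z=-y_3\}$. On it, for $\varepsilon=\pm1$,
$$a+\varepsilon q_n=(c-2\varepsilon)\,y_1y_2+(c-m+2\varepsilon)(y_1+y_2)y_3+(4\varepsilon-m)\,y_3^2.$$
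Up to a constant, the discriminant of this form is
$$(c-2\varepsilon)\big(m^2-(c+6\varepsilon)m+c^2+12\big).$$
The other eight nodes give the same expression, with $m$ replaced by $m$, $\zeta m$ or $\zeta^2m$. Choose $\varepsilon$ with $c\neq2\varepsilon$. A monic quadratic polynomial cannot have three distinct roots, so (b) is equivalent to
$$m=0,\qquad c^2=-12.$$

There are $40$ choices of $p$, permuted transitively by $\fS_6$. There are two choices of $c$, exchanged by $s$. So we have found one $W_s$-orbit of $80$ spaces, each of which meets all the special spaces. It remains to show that they lie in $\LL^\circ$.

\smallskip
We apply Proposition \ref{smooth}(2) to $Y=\{p=a-r=0\}\subset\PP$, noting that $\sum p_i^3=3\neq0$. Substitution gives $b|_{p^\perp}=4\sigma_2^2-16\sigma_1(\sigma_3+z^3)$. Hence the image of $Y$ is the quartic surface
$$\bar Y=\{\sigma_2^2-\sigma_1\sigma_3-\sigma_1z^3=0\}.$$
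At a singular point of $\bar Y$ we have $\sigma_1z=0$. If $\sigma_1=0$ we find the six points above, and they are ordinary nodes. If $z=0$ we find the singular points of the plane quartic $\sigma_2^2=\sigma_1\sigma_3$. This is the Cremona transform of the smooth conic $\sigma_1^2=\sigma_2$. Its only singularities are nodes at the three coordinate points, and there $\bar Y$ has singularities of type $A_2$.

The map $Y\to\bar Y$ is an isomorphism outside these nine points, and $Y$ contains the whole fibres of $t$ over them. By adjunction $\omega_Y$ is trivial. Since $\bar Y$ has rational double points, a generator of $\omega_Y$ is regular on any resolution. So the conductor of $Y$ is zero, and $Y$ is a normal crepant partial resolution of $\bar Y$. By (I) and Lemma \ref{special}, it has at least $6+3\cdot2=12$ exceptional curves. The minimal resolution has exactly $12$. So $Y$ is the minimal resolution, and it is smooth.
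\end{proof}

\begin{proof}[\sf Proof of Theorem B]
By Proposition \ref{wp}, the sheets of $\mathfrak p$ are the cosets $W/\Gamma$. The stabilizer of a double six is the centralizer of a reflection. So Theorem {\sf A} gives $\mathcal D_6^\circ=\LL^\circ/W_s$. By (\ref{chart}), $\mathcal X^\circ$ is open in this variety. Its complement is the image of the irreducible Schubert divisor $\{A\cap A_0\ne0\}$, which meets $\LL^\circ$ by Proposition \ref{base}.

This embedding is a birational map over $\cA_5$. Since $W_s$ is its own normalizer in $W$, there is only one such map, so it is $\phi$. The orbifold statement of Theorem {\sf A} says that $a\mapsto JX_a$ lifts to a local isomorphism with the Siegel space. This is local Torelli. The description of the fibres follows from Theorem {\sf A} as well.

By Proposition \ref{base}, the image of $\mathcal X^\circ$ omits exactly one point $J_0$ of $\cA_5^\circ$. The corresponding stabilizer in $W$ has order $51840/80=648$. So $J_0$ has $1296$ automorphisms.
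\end{proof}

\begin{proof}[\sf Proof of Theorem C]
The theta divisor of a five-dimensional Jacobian, or of a product, has a singular locus of positive dimension. So these varieties lie in $N_0'$. Thus, for regular $X_a$, the variety $JQ_a$ is indecomposable and is not a Jacobian. By Clemens and Griffiths \cite{CG}, it is a birational invariant of $Q_a$, and $Q_a$ is not rational.

Conversely, let $g\in W$ and define $a'$ by $A_{a'}=gA_a$. We claim that $Q_a$ and $Q_{a'}$ are birational for general $a$. It suffices to check this on generators of $W$. For $g=s$, both are birational to $X_a$. For $g\in\Gamma$, the two conic bundles have the same discriminant double cover, up to an automorphism of $S$. The Brauer classes of their generic fibres then have the same residues. So they are equal, because $\operatorname{Br}S=0$, see \cite{AM}. The generic conics are therefore isomorphic, and the claim follows.

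Now let $X_a$ and $X_{a'}$ be any two regular quartics with the same period. By Theorem {\sf B}, $A_{a'}=gA_a$ for some $g$. Moving $a$ along a general curve, we obtain two smooth projective families whose general fibres are birational. After a finite base change their generic fibres are birational. Kontsevich and Tschinkel \cite[Theorem 1]{KT} have proved that, for two smooth proper families over a smooth curve, this implies that all corresponding fibres are birational. So $Q_a$ and $Q_{a'}$ are birational.
\end{proof}

\section{Igusa pencils and modular forms}

Two divisors of $\cA_5'$ lie outside $\cA_5^\circ$, namely $D$ and $N_0'$. To find them on the side of $\LL$, let $\tilde\LL\to\LL$ be the blowing up of the $36$ special points. Note that these points lie on $\Delta$. We denote by $E$ the exceptional divisor, by $E_0$ its component over $A_0$, and by $H$ the pull-back of the Pl\"ucker class.

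\begin{lemma}\label{boundary}
The divisor $\Delta$ dominates $D$.
\end{lemma}

\begin{proof}
Since $\Delta$ is an $s$-invariant divisor, Lemma \ref{xi} shows that it is not contained in $\Xi$. Nor is it contained in all the Schubert divisors $\{A\cap\Lambda_y\ne0\}$, which are irreducible and distinct. So a general $A\in\Delta$ is admissible.

By Proposition \ref{prym}, $C_A$ is singular, and $A\mapsto C_A$ is quasi-finite. Hence $C_A$ is a general singular member of $|-2K_S|$, that is, an irreducible curve with one node. By (VI), the pairs $(C_A,\eta_A)$ fill a boundary divisor of $\overline{\mathcal R}_6$. If $\eta_A$ were trivial on the normalization, the residue theorem would force all sections of $\omega_{C_A}\otimes\eta_A$ to vanish at the node. But this bundle is globally generated. So the boundary divisor is $\Delta_0'$, and we conclude by (V).
\end{proof}

\begin{lemma}\label{exceptional}
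The divisor $E_0$ dominates $N_0'$.
\end{lemma}

\begin{proof}
Near $A_0$, the inverse $a^{-1}$ is a system of coordinates on $\LL$. So a general point of $E_0$ is the limit of $A_{a/\mu}$ as $\mu\to0$, with $a$ general. The conic bundles $\{a=\mu r\}$ tend to $Q=\{a=0\}\subset\PP$. Since $\Sym^2V^*$ generates $\Sym^2\cP^*$, the discriminant $C$ of $Q$ is smooth.

We claim that the discriminant map $|\OO_\PP(2)|\dashrightarrow|-2K_S|$ is unramified at $Q$. Let $\cF$ be the cokernel of $a:\cP\to\cP^*$. The differential of the discriminant map is induced by the last arrow of the exact sequence
$$0\to\wedge^2\cP\to\cP\otimes\cP^*\to\Sym^2\cP^*\to\cF^2\to0,$$
which is obtained as (\ref{sym}). So it suffices to show that $H^1(\wedge^2\cP)=0$ and that $\cP$ is simple.

We have $\wedge^2\cP=\cP^*(K_S)$ and $\mathcal K^*(K_S)=\mathcal K$. The bundle $\Lambda$ has no cohomology and sits in $0\to\mathcal K\to\Lambda\to\cP\to0$. By Serre duality,
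$$h^1(\wedge^2\cP)=h^1(\cP)=h^2(\mathcal K)=h^0(\mathcal K)=0.$$
Since $H^0(\cP^*)=V^*$, an automorphism of $\cP$ is induced by an automorphism of $V$ which preserves every $P_y$, and hence $B$. As $\Aut B$ is finite, $\cP$ is simple. This proves the claim.

By the claim and (VI), $E_0$ dominates a divisor of $\mathcal R_6$. By (V), the Prym map contracts no divisor. So $E_0$ dominates a divisor of $\cA_5$. This divisor cannot meet $\cA_5^\circ$, because $\LL^\circ\to\cA_5^\circ$ is finite and $A_0\notin\LL^\circ$.
\end{proof}

\begin{proof}[\sf Proof of Theorem D]
By Theorem {\sf A} and the last two lemmas, $\tilde\LL/W$ and $\cA_5'$ are isomorphic in codimension one. The stabilizer of $A_0$ is $W_s$. The involution $s$ acts by $-1$ on $T_{A_0}\LL$, and it is the only nontrivial element of $W_s$ which acts by a scalar. With Lemma \ref{small}, this shows that $\tilde\LL\to\tilde\LL/W$ is ramified in codimension one exactly along $E$, with index two.

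We pull back classes from $\cA_5'$ to $\tilde\LL$. Since $K_{\tilde\LL}=-6H+14E$, fact (IV) gives
$$108\lambda-14D=2E,\qquad 6\lambda-D+E=-6H+14E.$$
The Picard group of $\tilde\LL$ has no torsion, so
\begin{equation}\label{classes}
2\lambda=7H-15E,\qquad D=27H-58E,\qquad H=116\lambda-15D.
\end{equation}

We linearize $\OO(H)$ as the dual of the determinant of the tautological bundle. Then $s$ acts by $-1$ on the fibres of both $\OO(H)$ and $\OO(E)$ along $E_0$. So it acts trivially on the fibres of $\OO(7H-15E)$ along $E_0$, as it does on those of the pull-back of $2\lambda$. The only nontrivial character of $W$ takes the value $-1$ on $s$. Hence the first identity in (\ref{classes}) respects the linearizations. Taking invariant sections of its multiples, we obtain the isomorphism of graded rings.

A multiple of $H$ descends to an ample line bundle on $\LL/W$. So a multiple of $116\lambda-15D$ moves without fixed components. On the other hand,
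$$k\lambda-mD=\big(\tfrac72k-27m\big)H+\big(58m-\tfrac{15}2k\big)E.$$
If $k/m<116/15$, the coefficient of the exceptional divisor $E$ is positive. Then every effective divisor in a multiple of this class contains $N_0'$. So the moving slope is $116/15$.
\end{proof}

\begin{remark}
The divisor $E_0/\fS_6$ is birational to $|\OO_{\PP^4}(2)|/\fS_6$. This is Verra's moduli space of Igusa pencils $\langle a^2,b\rangle$. By Lemma \ref{exceptional} it is birational to $N_0'$. Since it is rational by \cite{V}, the divisor $N_0'$ is rational.
\end{remark}

\begin{remark}
By Theorem {\sf B}, the map $\mathfrak j:\mathcal X^\circ\to\cA_5^\circ$ fails to be finite exactly over the image of the $36$ Schubert divisors defined by the special spaces. The multiplicity at $A_0$ of the divisor defined by $A'$ is $\dim A'\cap A_0$. By Lemma \ref{special}, these multiplicities add up to $5+15\cdot3+20=70$. So the image is an irreducible divisor of class
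$$36H-70E=396\lambda-50D.$$
\end{remark}

\end{document}
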